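\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\RG}{\mathrm{RG}}

\begin{document}

\title{Rank, combinatorial cost and distortion in a free-by-cyclic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a free-by-cyclic group with a Farber sequence of subgroups whose ranks grow arbitrarily slowly with the index, while their Schreier graphs have combinatorial cost greater than $1$. The same group has free ergodic actions of cost $1$ whose distortion functions grow arbitrarily fast. This answers two questions of Ab\'ert, Gelander and Nikolov.

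Our main tool determines, up to a constant factor, by how much the cost exceeds $1$, for every free action of a class of one-relator products. The answer is the least density of a contagious set for a bootstrap percolation. We apply this to actions built from the depth-robust graphs of circuit complexity.
\end{abstract}

\maketitle

\section{Introduction}

The most successful general way to bound the rank of a subgroup of large finite index is to rewire its Schreier graph. Ab\'ert, Gelander and Nikolov \cite{AGN} used rewirings to show that the rank, and the logarithm of the torsion in first homology, grow sublinearly in right angled lattices of higher rank. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} extended the result on rank to all lattices in higher rank simple Lie groups, and Slutsky \cite{Sl} recently proved the torsion statement for torsion-free higher rank lattices.

Two questions about the method itself were left open in \cite{AGN}. Does rewiring always detect the true growth of the rank? And is there a universal bound on the complexity of a nearly optimal rewiring? We show that both have a negative answer, already for an extension of a finitely generated free group by $\Z$.

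\subsection{Rank gradient versus combinatorial cost}
Let $\Gamma$ be a group with a finite symmetric generating set $S$ containing $1$, and write $d(\Gamma)$ for its minimal number of generators. A sequence $(\Gamma_n)$ of finite index subgroups is \emph{Farber} if, for each $\gamma\ne1$, the proportion of cosets of $\Gamma_n$ fixed by $\gamma$ tends to $0$. Its \emph{rank gradient} is
\[
\RG(\Gamma,(\Gamma_n))=\lim_{n\to\infty}\frac{d(\Gamma_n)-1}{|\Gamma:\Gamma_n|},
\]
provided the limit exists. A \emph{rewiring} of a sequence of finite graphs $(G_n)$ is a sequence $(G_n')$ on the same vertex sets whose graph metrics are uniformly bi-Lipschitz to the original ones. Elek's \emph{combinatorial cost} $\cc(G_n)$ is the infimum of $\liminf |E(G_n')|/|V(G_n')|$ over all rewirings \cite{El}.

For a Farber sequence whose rank gradient exists, one has \cite{AGN}
\begin{equation}\label{ineq}
\RG(\Gamma,(\Gamma_n))\le \cc(\Sch(\Gamma,\Gamma_n,S))-1 .
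\end{equation}
Equality holds for chains \cite{El,AGN}, where both sides are given by the cost of a profinite action \cite{AN}. It also holds whenever $\Gamma$ has fixed price, by Ab\'ert and T\'oth \cite{AT} and by Carderi, Gaboriau and de la Salle \cite{CGS}. Whether it always holds is asked in \cite[Section 4]{AGN}. It fails badly.

\begin{theorem}\label{main1}
There are a free-by-cyclic group $\Gamma$ and a constant $c>0$ with the following property. For every function $\psi:\mathbb N\to\mathbb R$ tending to infinity, $\Gamma$ has a Farber sequence $(\Gamma_n)$ with
\[
d(\Gamma_n)\le\psi(|\Gamma:\Gamma_n|)\qquad\text{and}\qquad \cc(\Sch(\Gamma,\Gamma_n,S))\ge1+c .
\]
In particular, the inequality \eqref{ineq} can be strict.
\end{theorem}

Here free-by-cyclic means $F_k\rtimes\Z$ with $k$ finite, so $\Gamma$ is finitely presented. The subgroups $\Gamma_n$ have very small generating sets, but no rewiring of bounded distortion can certify even that their rank is sublinear in the index.

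\subsection{The distortion function}
All actions are on the right. Let $\Gamma$ act on a probability space $(X,\mu)$ preserving the measure (a p.m.p.\ action). Let $\mathcal G=X\times\Gamma$ be the groupoid of the action, with its natural measure $\widetilde\mu$. The \emph{cost} of $X$ is the infimum of $\widetilde\mu(T)$ over the Borel sets $T$ generating $\mathcal G$. We say that $T$ has \emph{distortion at most $L$} if $T\subseteq X\times S^L$ and every element of $X\times S$ is a product of at most $L$ elements of $T^{\pm1}$.

The \emph{distortion function} $\delta(x)$ of the action is the least distortion of a generating set of measure at most $\cost(X)+1/x$. It was introduced in \cite{AGN}, where subexponential growth of its finite analogue is shown to force subexponential growth of torsion. It is asked in \cite[Section 8.2]{AGN} whether $\delta$ is at most exponential for every free action of a finitely generated group. In fact no bound exists, even for a fixed group.

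\begin{theorem}\label{main2}
Let $\Gamma$ be the group of Theorem \ref{main1}. For every non-decreasing function $f:\mathbb R^+\to\mathbb R$ there is a free ergodic p.m.p.\ action of $\Gamma$ of cost $1$ such that $\delta(x)>f(x)$ for all large $x$.
\end{theorem}

\subsection{Cost and bootstrap percolation}
By the results quoted above, a group as in Theorem \ref{main1} cannot have fixed price. The first group without fixed price was found very recently by OpenAI \cite{OAI}. The lower bound proved there is for the Bernoulli action, and uses random finite models and the Arzhantseva--Ol'shanskii method. We need a bound that applies to all actions.

Let $P$ be a finitely generated group, let $m\ge2$, and let $h_1,\dots,h_m\in P$ freely generate a free subgroup $H$. Given signs $\varepsilon_j=\pm1$, set
\begin{equation}\label{group}
\Gamma=\langle P,t\mid w\rangle,\qquad w=t^{\varepsilon_1}h_1t^{\varepsilon_2}h_2\cdots t^{\varepsilon_m}h_m .
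\end{equation}
The group of \cite{OAI} is of this form. Put $u_0=1$ and $u_j=u_{j-1}t^{\varepsilon_j}h_j$. Let $a_j=u_{j-1}$ if $\varepsilon_j=1$, and $a_j=u_{j-1}t^{-1}$ if $\varepsilon_j=-1$.

In a $\Gamma$-space $X$, the loop $w$ starting at $x$ passes through the $t$-edges with tails $xa_1,\dots,xa_m$. We call these points the \emph{entries of the cell $x$}. A set $U=U_0\subseteq X$ of infected points spreads by the rule
\[
U_{n+1}=U_n\cup\{xa_j\mid x\in X,\ 1\le j\le m,\ xa_i\in U_n\text{ for all }i\ne j\}.
\]
We call $U$ \emph{contagious} if $U_\infty=\bigcup_nU_n$ is conull. Let $\rho(X)$ be the infimum of the measures of contagious sets.

\begin{theorem}\label{formula}
Let $\Gamma$ be as in \eqref{group} and suppose that $P$ has fixed price $1$. Then every free p.m.p.\ action $X$ of $\Gamma$ satisfies
\[
\frac{\rho(X)}m\le\cost(X)-1\le\rho(X).
\]
\end{theorem}

The proof begins with an inequality for amalgams from \cite{OAI}, which rests on Gaboriau's deployment method \cite{Ga}. The second step is a measurable version of Stallings' folding \cite{St}. A similar count of folds, for finitely generated subgroups of free groups, appears in the work of Puder \cite{Pu}.

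\subsection{Depth-robust graphs}
Under Theorem \ref{formula}, bounded distortion forces the infection to finish in bounded time, whereas the rank is indifferent to time. So we look for finite actions in which a small set infects everything, but only a large set can do so quickly.

The combinatorial source of this behavior is the existence of acyclic digraphs of bounded degree that keep long directed paths after any small proportion of the vertices is deleted. These are due to Schnitger \cite{Sc}, and were studied from the viewpoint of graph limits by Cs\'oka and Grabowski \cite{CG}. Our infection rule has no preferred direction, and we impose one by replacing each vertex of the digraph with an expander.

\medskip

Section \ref{sec:cost} proves Theorem \ref{formula} and its version for bounded distortion. The group is constructed in Section \ref{sec:group}, and the lower bound for fast infection is proved in Section \ref{sec:fast}. Theorems \ref{main1} and \ref{main2} are deduced in Section \ref{sec:proofs}. Section \ref{sec:open} lists what remains open.

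\section{Cost and bootstrap percolation}\label{sec:cost}

In this section $\Gamma$ is any group of the form \eqref{group}. The group
\[
A=\langle t,h_1,\dots,h_m\mid w\rangle
\]
is free on $t,h_1,\dots,h_{m-1}$. By the Freiheitssatz, $h_1,\dots,h_m$ freely generate a subgroup of $A$. Hence $\Gamma=A*_HP$.

For a free action we identify the groupoid with the orbit relation, and write $R_L$ for the orbit relation of a subgroup $L$. A \emph{graphing} $\Psi$ is a countable family of measure preserving partial isomorphisms, viewed as a set of edges, and $C(\Psi)$ is the sum of the measures of their domains. For equivalence relations $E\subseteq T$, let $C(T:E)$ be the infimum of $C(\Psi)$ over the graphings with $E\vee\Psi=T$. Null sets are discarded without comment.

\subsection{Reduction to the free group}
The two statements in this subsection are from \cite[Sections 3 and 4]{OAI}. We include short proofs. For a measure preserving countable Borel equivalence relation $E$ on a finite measure space $(Z,\nu)$, put
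\[
\kappa(E)=\int_Z |[z]_E|^{-1}\,d\nu(z).
\]

\begin{lemma}\label{compress}
If $E\subseteq E'\subseteq T$ are such relations, then
\[
C(T:E')-\kappa(E')\le C(T:E)-\kappa(E).
\]
\end{lemma}

\begin{proof}
Let $E\vee\Psi=T$ and $\eta>0$. Take a set of measure less than $\kappa(E')+\eta$ that meets every $E'$-class. Let $Z_0$ be the union of its $E$-saturation and all the infinite $E$-classes. The $E$-classes outside $Z_0$ are finite, and a transversal for them has measure at least $\kappa(E)-\kappa(E')-\eta$.

Measure distances by counting $\Psi$-edges, with moves inside an $E$-class free of charge. For each class outside $Z_0$ choose, in a Borel way, an edge of $\Psi$ leading closer to $Z_0$. Different classes get different edges. Following the chosen edges defines a map $p:Z\to Z_0$ that is the identity on $Z_0$ and is constant on every other $E$-class.

Delete the chosen edges and replace every other edge $(z,z')$ by $(p(z),p(z'))$. Applying $p$ to paths shows that the new graphing, together with $E$, generates the restriction of $T$ to $Z_0$. So together with $E'$ it generates $T$. Its cost is at most $C(\Psi)-\kappa(E)+\kappa(E')+\eta$.
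\end{proof}

\begin{proposition}\label{amalgam}
Every free p.m.p.\ action $X$ of $\Gamma$ satisfies $C(R_A:R_H)\le\cost(X)-1$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a generating graphing that consists of finitely many restrictions of group elements. As $\Gamma$ is finitely generated, such graphings approximate the cost. Write these elements as words in $A\cup P$ and subdivide the edges accordingly. We get a finite measure space $(Z,\nu)$ containing $X$, a projection $Z\to X$, and two graphings $\Phi_A,\Phi_P$ on $Z$ with
\[
C(\Phi_A)+C(\Phi_P)-\nu(Z)=C(\Phi)-1 .
\]
Let $T_L$ be the pullback of $R_L$ to $Z$. Then $\Phi_A\subseteq T_A$, $\Phi_P\subseteq T_P$, and together they generate $T_\Gamma$.

Let $E_0$ be equality, and let $E_{n+1}=T_H\cap(E_n\vee\Phi_L)$, where $L$ is alternately $A$ and $P$. The numbers
\[
q_n=C(E_n\vee\Phi_A:E_n)+C(E_n\vee\Phi_P:E_n)-\kappa(E_n)
\]
do not increase. Indeed, Lemma \ref{compress} applies to the factor used at step $n$, and the term of the other factor cannot grow. Thus $q_n\le C(\Phi)-1$.

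Put $E=\bigcup_n E_n$ and $S_L=E\vee\Phi_L$, so that $S_A\cap T_H=S_P\cap T_H=E$. Join a pair in $T_A$ by a shortest chain with steps in $S_A\cup S_P$. If the chain had two or more steps, they would alternate and none would lie in $T_H$. Since the action is free, this contradicts the normal form theorem for $A*_HP$. A single step in $S_P\cap T_A$ lies in $T_H$, hence in $E$. Therefore $S_A=T_A$ and $E=T_H$. As $H$ is infinite, $\kappa(E_n)\to0$.

Finally, if $E_n\vee\Psi=E_n\vee\Phi_A$ then $T_H\vee\Psi=T_A$. Projecting $\Psi$ to $X$ gives $C(R_A:R_H)\le C(\Phi)-1+\kappa(E_n)$.
\end{proof}

\subsection{Folding}

\begin{proposition}\label{fold}
Every free p.m.p.\ action $X$ of $A$ satisfies $\rho(X)\le m\,C(R_A:R_H)$.
\end{proposition}

\begin{proof}
\emph{The forest.} Let $\mathcal T$ be the graph with two vertices $x^\circ$ and $x^\bullet$ for each $x\in X$, an edge $(x,j)$ from $x^\bullet$ to $(xa_j)^\circ$ for $1\le j\le m$, and an edge $(x,t)$ from $x^\circ$ to $(xt)^\circ$. It covers the graph with two vertices, $m$ parallel edges and one loop. A basis of the fundamental group of the latter is labelled by $t$ and the elements $a_j^{-1}a_{j+1}\in\langle t\rangle h_j\langle t\rangle$, $j<m$. These form a basis of $A$. Since $A$ acts freely, $\mathcal T$ is a forest.

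\emph{The base graph.} We define a graph $\mathcal B$ with a map to $\mathcal T$.
\begin{itemize}
\item Over $y^\circ$ there are two vertices $y^-$ and $y^+$. They stand for the tail $y$ and the head $yt$ of the $t$-edge at $y$.
\item Over $x^\bullet$ there are $m$ vertices $c_j(x)$, $j\in\Z/m$.
\item Over $(y,t)$ there is one edge, joining $y^+$ to $(yt)^-$.
\item Over $(x,j)$ there are two edges. With $y=xa_j$, they join $c_{j-1}(x)$ to $y^-$ and $c_j(x)$ to $y^+$ if $\varepsilon_j=1$. If $\varepsilon_j=-1$, the roles of $y^-$ and $y^+$ are exchanged.
\end{itemize}
The two neighbors of $c_j(x)$ stand for the points $xu_{j-1}t^{\varepsilon_j}$ and $xu_{j-1}t^{\varepsilon_j}h_j$. Hence $y^-$ and $(yh)^-$ lie in the same component of $\mathcal B$ for all $y\in X$ and $h\in H$.

Suppose $R_H\vee\Psi=R_A$ and let $\eta>0$. We may assume that $\Psi$ consists of restrictions of non-trivial elements of $A$. Choose a finite subfamily $\Psi_0$ such that
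\[
X'=\{y\in X\mid (y,yt)\notin R_H\vee\Psi_0\}
\]
has measure less than $\eta$. For each edge $(y_1,y_2)$ of $\Psi_0$, attach to $\mathcal B$ an arc from $y_1^-$ to $y_2^-$ that copies the geodesic from $y_1^\circ$ to $y_2^\circ$ in $\mathcal T$. The resulting graph maps to $\mathcal T$ with fibers of bounded size. In it, $y^-$ and $y^+$ are connected whenever $y\notin X'$.

\emph{Counting folds.} A \emph{fold} takes two edges that lie over the same edge of $\mathcal T$ and share an endpoint. It identifies them, and identifies their two other endpoints, which we call the \emph{far} endpoints. Split the edges of $\mathcal T$ into finitely many Borel matchings and go through these cyclically forever. At each step perform one fold, chosen in a Borel way, over every edge of the current matching where this is possible. Folds in the same step do not interact.

At any stage, call a vertex or an edge \emph{old} if it is in the image of $\mathcal B$, and \emph{new} otherwise. We measure sets of vertices, edges and folds by integrating the sizes of their fibers over $X$. Let $\chi$ be the measure of the new edges minus the measure of the new vertices. Initially $\chi=C(\Psi_0)$. We always have $\chi\ge0$, because sending a new vertex to the first edge of a shortest path to an old vertex is an injection into the new edges.

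A fold of two old edges does not affect $\chi$. Any other fold reduces the number of new edges by one. It also reduces the number of new vertices by one, unless the far endpoints are equal or both old. In these remaining cases we call the fold \emph{critical}. It follows that the critical folds, over all steps, have total measure at most $C(\Psi_0)$.

\emph{The contagious set.} For each critical fold with far endpoints over $y^\circ$, put $y$ into $U$. For each critical fold with far endpoints over $x^\bullet$, put all the entries of the cell $x$ into $U$. Then $\mu(U)\le mC(\Psi_0)$.

Let $\approx$ be the equivalence relation on the vertices of $\mathcal B$ generated by
\[
y^-\approx y^+\quad (y\in U_\infty),\qquad c_{j-1}(x)\approx c_j(x)\quad(xa_j\in U_\infty).
\]
If $c_{j-1}(x)\approx c_j(x)$, then either $xa_j\in U_\infty$ or all the other entries of the cell lie in $U_\infty$. By the infection rule, the second case implies the first. So for $y=xa_j$,
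\begin{equation}\label{closed}
c_{j-1}(x)\approx c_j(x)\iff y\in U_\infty\iff y^-\approx y^+ .
\end{equation}

We claim that any two vertices of $\mathcal B$ that become identified are $\approx$-equivalent. We argue by induction on the step. Two distinct old vertices merge either in a critical fold or in a fold of two old edges. In the first case the whole fiber of $\mathcal B$ in question is one $\approx$-class, by the choice of $U$. In the second case the folded edges are the images of the two edges of $\mathcal B$ over some $(x,j)$. They share an endpoint, so the induction hypothesis and \eqref{closed} show that their far endpoints in $\mathcal B$ are equivalent. This proves the claim.

Every fiber is finite, so it changes only finitely often. The limit graph admits no fold. It therefore immerses in the forest $\mathcal T$, and each of its components embeds. For $y\notin X'$ the vertices $y^-$ and $y^+$ have thus been identified, and $y\in U_\infty$. So $U\cup X'$ is contagious, and its measure is at most $mC(\Psi)+\eta$.
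\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Propositions \ref{amalgam} and \ref{fold} give the lower bound, with no assumption on the price of $P$. For the upper bound, the relator $w$ shows that if a relation contains $R_P$ and the $t$-edges at all but one of the entries of a cell, then it contains the last one too. Hence $R_P$ and the $t$-edges at a contagious set generate $R_\Gamma$.
\end{proof}

\subsection{Bounded distortion and bounded time}
For a p.m.p.\ action $X$, not necessarily free, let $\cost_L(X)$ be the infimum of the measures of generating sets of distortion at most $L$. Let $\rho_D(X)$ be the infimum of $\mu(U)$ over the sets $U$ for which $U_D$ is conull. Let $B=\{0,1\}^\Gamma$ be the Bernoulli action with the uniform product measure. It is essentially free.

\begin{proposition}\label{compact}
For all $L\ge1$ and $\eta>0$ there is $D$ such that every p.m.p.\ action $X$ of $\Gamma$ satisfies
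\[
\rho_D(X\times B)\le m(\cost_L(X)-1)+\eta .
\]
\end{proposition}

\begin{proof}
Suppose not. Then for every $n$ there are an action $X_n$ and a generating set $T_n$ of distortion at most $L$ with
\begin{equation}\label{contra}
\rho_n(X_n\times B)>m(\widetilde\mu(T_n)-1)+\eta .
\end{equation}
View a pair $(g,\gamma)\in\Gamma\times S^L$ as an edge from $g$ to $g\gamma$. Let $Z$ be the compact $\Gamma$-space of those subsets of $\Gamma\times S^L$ in which $g$ and $gs$ are at distance at most $L$ for all $g\in\Gamma$ and $s\in S$. The map $x\mapsto\{(g,\gamma)\mid(xg,\gamma)\in T_n\}$ from $X_n$ to $Z$ is equivariant. Let $\nu_n$ be the image measure. After passing to a subsequence, $\nu_n$ converges weakly to an invariant measure $\nu$.

The clopen set $\{(\zeta,\gamma)\mid(1,\gamma)\in\zeta\}\subseteq Z\times S^L$ generates the groupoid of $Z$. With respect to $\nu_n$ it has measure $\widetilde\mu(T_n)$. So these numbers converge to some $a$, and the free action $(Z,\nu)\times B$ has cost at most $a$.

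By Propositions \ref{amalgam} and \ref{fold}, there are $U\subseteq Z\times B$ and $D$ such that the measures of $U$ and of the complement of $U_D$ add up to less than $m(a-1)+\eta/2$. The set $U_D$ is a fixed Boolean combination of finitely many translates of $U$, so we may take $U$ clopen. Let $V$ be the union of $U$ and the complement of $U_D$. Then $V$ is clopen and $V_D=Z\times B$. For large $n$, the preimage of $V$ in $X_n\times B$ has measure less than $m(a-1)+\eta/2$ and infects everything in $D\le n$ steps. This contradicts \eqref{contra}.
\end{proof}

\section{The group and its actions on the integers}\label{sec:group}

\subsection{Robust systems of permutations}
We use the following weak form of the theorem of \cite{Sc}. Another proof is given in \cite{CG}.

\begin{theorem}[Schnitger]\label{schnitger}
There are $\Delta\in\mathbb N$ and $\alpha_0>0$ such that for every $n$ some non-empty finite acyclic digraph, with all degrees at most $\Delta$, has the following property. Every set of vertices that meets all directed paths with $n$ vertices contains at least a proportion $\alpha_0$ of the vertices.
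\end{theorem}

Put $r=2\Delta+1$ and $\alpha=\alpha_0/2$.

\begin{definition}
A \emph{system} of size $M$ is a list $\pi_1,\dots,\pi_r$ of fixed point free permutations of $\Z/M$, closed under taking inverses, with $\pi_1(v)=v-1$. An \emph{increasing path} is a sequence of integers $0\le v_1<\dots<v_n<M$ in which each term is sent to the previous one by some $\pi_i$. The system is \emph{$n$-robust} if every set that meets all increasing paths with $n$ terms has at least $\alpha M$ elements.
\end{definition}

An $n$-robust system is $n'$-robust for all $n'\le n$. Such systems exist for every $n$. Indeed, take the digraph of Theorem \ref{schnitger}, add an isolated vertex if necessary to make its order $M$ even, and number the vertices so that all edges go up. Split the edges into $2\Delta-1$ matchings, extend each matching to a fixed point free involution, and add the permutations $v\mapsto v\pm1$.

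\subsection{The group}
Fix $\ell$ so large that $m=2+2r\ell$ satisfies
\begin{equation}\label{ell}
\ell-1\ge6(r+2)\sqrt m .
\end{equation}
Let $F$ be the free group on $k_1,\dots,k_m,g_0,\dots,g_{r+1}$. Let $K=\langle k_1,\dots,k_m\rangle$ and $P=F\times\langle z\rangle\cong F\times\Z$. The group $P$ has fixed price $1$ by \cite{Ga}.

Divide $\{3,\dots,m\}$ into consecutive intervals $J_1,\dots,J_r$ of length $2\ell$. Set
\[
(f_1,\varepsilon_1)=(1,1),\qquad(f_2,\varepsilon_2)=(g_0,1),\qquad(f_j,\varepsilon_j)=(g_i,(-1)^j)\quad(j\in J_i).
\]
From now on
\[
\Gamma=\langle P,t\mid w\rangle,\qquad w=\prod_{j=1}^mf_j\,t^{\varepsilon_j}k_j\,f_j^{-1}.
\]
This has the form \eqref{group} with $h_j=k_jf_j^{-1}f_{j+1}$, where $f_{m+1}=1$. The $h_j$ freely generate a free group, since the retraction $P\to K$ sends them to a basis. We have
\begin{equation}\label{pairs}
a_{j+1}=a_jk_j\qquad\text{for odd }j\ge3 .
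\end{equation}
The generator $g_{r+1}$ will only serve to make an action ergodic.

\subsection{Actions on the integers}
A system of size $M$ defines an action of $\Gamma$ on $\Z$ as follows. The elements $t$, $k_j$ and $g_{r+1}$ act trivially, and
\[
bz=b+M,\qquad bg_0=b-M .
\]
For $1\le i\le r$, we let $bg_i$ be the unique integer with
\[
b-M<bg_i<b,\qquad bg_i\equiv\pi_i(b)\pmod M .
\]
These maps are bijections that commute with $z$, and $w$ acts trivially. The action is transitive, because $bg_1=b-1$. Note that $bu_{j-1}=ba_j=bf_j$.

A \emph{normalized cocycle} with values in a group $Q$ is a map $\beta:\Z\times\Gamma\to Q$ such that $\beta(b,\gamma\gamma')=\beta(b,\gamma)\beta(b\gamma,\gamma')$ and $\beta(b,z)=1$. Let
\[
I=\{0,\dots,M-1\}\times\{t,k_1,\dots,k_m,g_0,\dots,g_{r+1}\}.
\]

\begin{lemma}\label{cocycle}
Every map $I\to Q$ extends uniquely to a normalized cocycle.
\end{lemma}

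\begin{proof}
A cocycle amounts to a choice of values on the generators that satisfies the defining relations at every $b$. The commutation relations with $z$ say that $\beta(\cdot,e)$ is $M$-periodic for each generator $e$ of $F$. This determines $\beta$ on $P$. Writing $\sigma_b=\beta(b,t)$, the remaining relations are
\[
\prod_{j=1}^m\sigma_{bf_j}^{\varepsilon_j}\,\beta(bf_j,h_j)=1\qquad(b\in\Z).
\]
In the equation at $b$, the unknowns $\sigma_b$ and $\sigma_{b-M}$ occur exactly once each, and all other indices lie strictly between $b-M$ and $b$. Given $\sigma_0,\dots,\sigma_{M-1}$, the equations with $b\ge M$ successively define $\sigma_M,\sigma_{M+1},\dots$, and those with $b<M$ successively define $\sigma_{-1},\sigma_{-2},\dots$.
\end{proof}

Let $F_I$ be the free group on $I$, and let $\beta_I$ be the normalized cocycle that extends the inclusion $I\to F_I$. Let $\Lambda\le\Gamma$ be the stabilizer of $0$.

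\begin{lemma}\label{free}
The group $\Lambda$ is free of rank at most $|I|$. If $\gamma\ne1$ fixes $b$, then $\beta_I(b,\gamma)\ne1$.
\end{lemma}

\begin{proof}
For $b=v+nM$ with $0\le v<M$, put $s_b=g_1^{-v}z^n$, so that $0s_b=b$. Then $(b,\gamma)\mapsto s_b\gamma s_{b\gamma}^{-1}$ is a normalized cocycle with values in $\Lambda$. By Lemma \ref{cocycle}, it is the image of $\beta_I$ under a homomorphism $F_I\to\Lambda$. If $\gamma$ fixes $b$, this homomorphism sends $\beta_I(b,\gamma)$ to $s_b\gamma s_b^{-1}$, which proves the second assertion. Taking $b=0$ shows that $\Lambda$ is isomorphic to a retract of $F_I$, which proves the first.
\end{proof}

For the system of size $2$, the group $\Gamma$ acts on $\Z$ by translations, and $\Lambda$ is the kernel of a surjection $\Gamma\to\Z$. Hence \emph{$\Gamma$ is free-by-cyclic}.

\section{Fast infection needs a large set}\label{sec:fast}

Fix a system of size $M$. Each element of $\Gamma$ acts on $\Z$ by adding an integer that depends only on the residue modulo $M$. So $\Gamma$ also acts on $Y=\Z/MN$ for every $N$, and on the profinite completion $Y=\widehat\Z$, preserving the Haar measure.

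Let $\Gamma'=\langle t,K,g_0,\dots,g_r\rangle$. This group contains the $a_j$, so the infection process makes sense for any action of $\Gamma'$. Call a p.m.p.\ action of $K$ \emph{expanding} if the operator $\sum_{j=1}^m(k_j+k_j^{-1})$ has norm at most $3\sqrt m$ on the $L^2$ functions of mean zero. Put
\[
\theta=\frac1{\sqrt m},\qquad c=\frac{\alpha\theta}{4m}.
\]

\begin{proposition}\label{fast}
Suppose that the system is $(2D+1)$-robust. Let $\Gamma'$ act on a product of probability spaces $X=Y\times W$, covering its action on $Y$ and preserving the measures on the fibers. If the action of $K$ on every fiber $\{b\}\times W$ is expanding, then $\rho_D(X)\ge2mc$.
\end{proposition}

\begin{proof}
Let $U\subseteq X$ be such that $U_D$ is conull. The \emph{density} of a subset of $X$ at $b\in Y$ is the measure of its fiber over $b$. Call $b$ \emph{heavy} if $U$ has density greater than $\theta/2$ at $b$, and \emph{light} otherwise. Let $\tau(b)$ be the least $n$ for which $U_n$ has density greater than $\theta$ at $b$. Then $\tau\le D$, and $\tau(b)\ge1$ for light $b$.

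We call the points $bg_i$, $1\le i\le r$, the \emph{lower neighbors} of $b$, and the points $bg_i^{-1}$ its \emph{upper neighbors}. As the system is closed under inverses, the upper neighbors of $b$ are exactly the lower neighbors of $b+M$. A cell is \emph{ready at time $n$} if at most one of its $m$ entries lies outside $U_n$.

\medskip
\textbf{Step 1.} \emph{If $b$ has a lower neighbor with $\tau\ge n\ge1$, then the cells that are ready at time $n-1$ have density at most $\theta/(2r+4)$ at $b$.}

Let $bg_i$ be this neighbor. Let $V$ be the fiber of $U_{n-1}$ over it and let $\lambda$ be the measure on that fiber, so $\lambda(V)\le\theta$. Expansion gives
\[
\sum_{j=1}^m\lambda(V\cap Vk_j^{-1})\le m\lambda(V)^2+\tfrac32\sqrt m\,\lambda(V)<3 .
\]
By \eqref{pairs}, a ready cell $x$ over $b$ satisfies $xa_j\in V\cap Vk_j^{-1}$ for at least $\ell-1$ of the odd indices $j\in J_i$. So the ready cells have density at most $3/(\ell-1)$, and \eqref{ell} gives the assertion.

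\medskip
\textbf{Step 2.} \emph{If $b$ is light, then either all its lower neighbors have $\tau<\tau(b)$, or all its upper neighbors do.}

Let $n=\tau(b)$ and suppose that both alternatives fail. A cell with an entry over $b$ lies over one of the $r+2$ points
\[
b,\quad b+M,\quad bg_1^{-1},\ \dots,\ bg_r^{-1}.
\]
Each of these has a lower neighbor with $\tau\ge n$. For the first two this is our assumption, and for the others the neighbor is $b$ itself.

Every point of $U_n\setminus U$ was infected by a cell that is ready at time $n-1$. A cell infects at most one point during the whole process, since afterwards all its entries are infected. By Step 1, the density of $U_n$ at $b$ is therefore at most
\[
\frac\theta2+(r+2)\frac{\theta}{2r+4}=\theta .
\]
This contradicts the definition of $\tau(b)$.

\medskip
\textbf{Step 3.} \emph{Let $b_{-D},\dots,b_D$ be a sequence in which each term is a lower neighbor of the next. Then one of the terms is heavy.}

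Suppose that all the terms are light, and that the first alternative of Step 2 holds at $b_0$. Then $\tau(b_{-1})<\tau(b_0)$. Since $b_0$ is an upper neighbor of $b_{-1}$, the second alternative fails at $b_{-1}$, so the first holds there. Continuing in this way gives
\[
D\ge\tau(b_0)>\tau(b_{-1})>\dots>\tau(b_{-D})\ge1,
\]
which is impossible. If the second alternative holds at $b_0$, the same argument applies to $b_0,b_1,\dots,b_D$.

\medskip
By Step 3 and robustness, for almost every $b\in MY$ at least $\alpha M$ of the points $b,b+1,\dots,b+M-1$ are heavy. So the heavy points have measure at least $\alpha$, and $U$ has measure at least $\alpha\theta/2=2mc$.
\end{proof}

\begin{lemma}\label{bernoulli}
If $W$ is an expanding action of $K$, then so is $W\times B$. In particular, $B$ and $B\times B$ are expanding.
\end{lemma}

\begin{proof}
The torsion-free group $K$ acts freely on the non-empty finite subsets of $\Gamma$. So the functions of mean zero on $B$ form a multiple of the regular representation of $K$. By Fell absorption, the same holds for the orthogonal complement of $L^2(W)$ in $L^2(W\times B)$. On the regular representation our operator has norm $2\sqrt{2m-1}<3\sqrt m$, by Kesten's theorem \cite{Ke}.
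\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Subgroups of small rank}
We need two facts about independent uniformly random permutations of a set of size $q\to\infty$. First, the expected proportion of fixed points of a given non-trivial word in them tends to $0$; see \cite{Ni}. Second, by Friedman's theorem \cite{Fr}, for every $\eta>0$ the non-trivial eigenvalues of the $2m$-regular graph defined by $m$ of them are at most $2\sqrt{2m-1}+\eta$ in absolute value, with probability tending to $1$. In particular, with probability tending to $1$ they define an expanding action of $K$. Such an action is transitive, since $3\sqrt m<2m$.

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{The actions.} Fix $n$ and an $n$-robust system, of size $M$. Let $\Omega$ be a set of size $q$, and let $\beta$ be a uniformly random normalized cocycle with values in $\mathrm{Sym}(\Omega)$. By Lemma \ref{cocycle}, its values on $I$ are independent and uniform. It defines an action of $\Gamma$ on $\Z\times\Omega$ by
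\[
(b,\omega)\gamma=(b\gamma,\ \omega\beta(b,\gamma)).
\]
The shift $b\mapsto b+M$ permutes the finite set of normalized cocycles. Hence it preserves the distribution of $\beta$, and there is $N_0$ such that all these cocycles are $MN_0$-periodic. For every multiple $N$ of $N_0$, the action descends to $\Z/MN\times\Omega$.

The action of $K$ on $\{b\}\times\Omega$ depends only on $b$ modulo $M$. With probability tending to $1$ as $q\to\infty$, all these $M$ actions are expanding.

Let $\gamma\in S^n\setminus\{1\}$. If $b\gamma=b$, then $\beta(b,\gamma)$ is a non-trivial word in the values of $\beta$ on $I$, by Lemma \ref{free}. Its distribution depends only on $b$ modulo $M$. Therefore the expected proportion of points of $\{0,\dots,MN_0-1\}\times\Omega$ that are fixed by $\gamma$ tends to $0$ as $q\to\infty$.

We may thus fix $q$ and $\beta$ so that all the fibers are expanding and this proportion is less than $1/n$ for every $\gamma\in S^n\setminus\{1\}$. Let $X_n=\Z/MN\times\Omega$, where $N$ is a large multiple of $N_0$. The displacement $b\gamma-b$ is bounded for $\gamma\in S^n$, so for large $N$ passing to $X_n$ creates no new fixed points. Hence every non-trivial element of $S^n$ fixes less than a proportion $1/n$ of $X_n$.

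The action on $X_n$ is transitive, because $\Gamma$ is transitive on $\Z$ and $K$ is transitive on each fiber. Let $\Gamma_n$ be the stabilizer of a point $(0,\omega)\in X_n$. Then $(\Gamma_n)$ is a Farber sequence.

\emph{The rank.} Let $\Lambda'$ be the stabilizer of $(0,\omega)$ in $\Z\times\Omega$. It has index at most $q$ in $\Lambda$, so $d(\Lambda')\le q|I|$ by Lemma \ref{free}. The group $\Gamma_n$ preserves the subset $MN\Z\times\{\omega\}$ of $\Z\times\Omega$. Its action there commutes with the shift by $MN$, so it is an action by translations, with kernel $\Lambda'$. Thus $\Gamma_n/\Lambda'$ is cyclic and
\[
d(\Gamma_n)\le q|I|+1 .
\]
This bound does not depend on $N$, while $|\Gamma:\Gamma_n|=MNq$. Taking $N$ large enough, we obtain $d(\Gamma_n)\le\psi(|\Gamma:\Gamma_n|)$.

\emph{The combinatorial cost.} Let $(G_n')$ be a rewiring of the Schreier graphs, with bi-Lipschitz constant $L_0$, and put $L=L_0^2+1$. By the labelling lemma of \cite[Section 4]{AGN}, the groupoid of $X_n$ has a generating set of distortion at most $L$ and measure at most
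\[
\frac{|E(G_n')|}{|X_n|}+\sum_{\gamma\in S^L\setminus\{1\}}\frac{|\{x\in X_n\mid x\gamma=x\}|}{|X_n|}.
\]
The sum tends to $0$. So it suffices to show that $\cost_L(X_n)\ge1+c$ for all large $n$.

Let $D$ be given by Proposition \ref{compact} for this $L$ and $\eta=mc$. For $n\ge2D+1$, Proposition \ref{fast} applies to $X_n\times B$ with $W=\Omega\times B$, by Lemma \ref{bernoulli}. Hence
\[
2mc\le\rho_D(X_n\times B)\le m(\cost_L(X_n)-1)+mc,
\]
as required. Taking $\psi$ sublinear gives $\RG(\Gamma,(\Gamma_n))=0$, so \eqref{ineq} is strict.
\end{proof}

\subsection{Actions of large distortion}

\begin{proof}[Proof of Theorem \ref{main2}]
For $n\ge1$ choose a positive integer $L_n\ge f(2^{n+1}/c)$. Let $D_n$ be given by Proposition \ref{compact} for $L_n$ and $\eta=2^{-n}mc$. Choose a $(2D_n+1)$-robust system, of size $M_n$. Let $Y_n$ be a copy of $\widehat\Z$ on which $g_0,\dots,g_r$ act according to this system.

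Let $Y$ be the disjoint union of the $Y_n$, where $Y_n$ has total mass $2^{-n}$. Let $g_{r+1}$ act on the non-atomic space $Y$ by any ergodic transformation, and let $t$, $z$ and $K$ act trivially. The relations of $\Gamma$ hold, so we get an ergodic action of $\Gamma$ on $Y$. Since $B$ is free and mixing, $X=Y\times B$ is free and ergodic.

Fix $N$. In each $Y_n$, infect the fibers over the points that are congruent to one of $0,\dots,M_n-1$ modulo $M_nN$. This set has measure $1/N$. It is contagious, because once the fibers over $b-M_n,\dots,b-1$ are infected, the cells over $b$ infect the fiber over $b$. Thus $\rho(X)=0$, and $\cost(X)=1$ by Theorem \ref{formula}.

The subset $Y_n\times B\times B$ of $X\times B$ is $\Gamma'$-invariant and has measure $2^{-n}$. Applying Proposition \ref{fast} and Lemma \ref{bernoulli} to it gives
\[
2^{-n}\cdot2mc\le\rho_{D_n}(X\times B)\le m(\cost_{L_n}(X)-1)+2^{-n}mc .
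\]
So $\cost_{L_n}(X)\ge1+2^{-n}c$. If $2^n/c<x\le2^{n+1}/c$, then no generating set of measure at most $1+1/x$ has distortion at most $L_n$, and $\delta(x)>L_n\ge f(x)$. Hence $\delta(x)>f(x)$ for all $x>2/c$.
\end{proof}

\section{Open problems}\label{sec:open}

\subsection{What determines the growth of the rank}
By \cite{AT}, the combinatorial cost of a local-global convergent sequence of graphs is the cost of its limit. Theorem \ref{main1} shows that this number need not give the rank gradient. It does not exclude that some other invariant of the limit does.

\begin{problem}
Are there two Farber sequences in one group that have the same local-global limit and different rank gradients?
\end{problem}

Our construction does not produce normal subgroups, and our bound on the ranks tends to infinity, however slowly.

\begin{problem}
Can \eqref{ineq} be strict for a Farber sequence of normal subgroups, or for a Farber sequence of bounded rank?
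\end{problem}

\subsection{Lattices}
The group $\Gamma$ was built for the purpose, and we prove nothing new about lattices in Lie groups or about the conjectures on torsion in \cite{AGN}. In higher rank simple groups both sides of \eqref{ineq} vanish by \cite{FMW}. In rank one it would be interesting to know whether the phenomenon found here occurs along arithmetically defined sequences.

\begin{problem}
Is \eqref{ineq} an equality for Farber sequences of congruence subgroups of an arithmetic lattice of rank one?
\end{problem}

\end{document}
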